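# Nielsen graphs beyond property (T)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Myropolska and Nagnibeda proved that the Nielsen graph $N_n(G)$ of an infinite elementary amenable group is nonamenable for large $n$. Property (T) of $\operatorname{Aut}F_n$ has since given this for $n\ge4$. We prove it in the optimal range $n\ge3$, and for much larger classes of groups, including all infinite linear groups. We extend their theorem on indicable groups to groups with a left-orderable quotient, with an asymptotically sharp Cheeger constant. Finally, we show that for infinite complex linear groups and $n\ge4$ the Nielsen graph stays nonamenable after dividing by conjugation. For this we prove the Grunewald–Lubotzky conjecture on linear representations of $\operatorname{Aut}F_n$, for all $n\ge3$.

## 1. Introduction

Throughout, $G$ is finitely generated, $n\ge\operatorname{rank}G$, and $F=F_n$. We write $\iota_g$ for conjugation by $g$.

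The vertices of the *Nielsen graph* $N_n(G)$ are the generating $n$-tuples of $G$, that is, the epimorphisms $x\colon F\to G$. Its edges are given by the moves
$$x_i\mapsto x_ix_j^{\pm1},\qquad x_i\mapsto x_j^{\pm1}x_i\quad(i\ne j),\qquad x_i\mapsto x_i^{-1},$$
which generate $\operatorname{Aut}F$. For a finite set $S$ of vertices, let $\partial S$ be the set of pairs $(x,\mu)$ with $x\in S$, $\mu$ a move and $\mu x\notin S$. The *Cheeger constant* is $h=\inf|\partial S|/|S|$, over nonempty finite $S$. If $h>0$, every component is infinite and nonamenable.

Let $\overline N_n(G)$ be the analogous graph on conjugacy classes of generating tuples. It is covered by $N_n(G)$, so its nonamenability is a stronger property. A group is *indicable* if it maps onto $\mathbb Z$.

### Previous results

- Myropolska and Nagnibeda [MN, Theorem 1.1] proved that $N_n(G)$ is nonamenable for indicable $G$ and $n\ge2$. Their estimate is $h(N_n(\mathbb Z))\ge1/(2n+1)$.
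- They showed that an infinite elementary amenable group maps onto a group with a normal subgroup $\mathbb Z^d$, $d\geq 1$, of finite index $i$. They deduced nonamenability for $n\ge\operatorname{rank}G+\log_2i+1$ [MN, Theorem 1.2]. They also showed that $N_n(D_\infty)$ is amenable for $n=2$ and nonamenable for $n\ge3$.
- Malyshev [Ma] proved $h(N_n(G))>0$ for virtually indicable $G$ and large $n$, and for uniformly nonamenable $G$ and all $n$. By [BG], the second class contains the linear groups that are not virtually solvable.
- By computer-assisted proofs [KNO, KKN, Ni], $\operatorname{Aut}F_n$ has property (T) for $n\ge4$. In these ranks all infinite components of $N_n(G)$ and $\overline N_n(G)$ are therefore uniformly nonamenable. This settles the question for $N_n(G)$ when $G$ is infinite and $n\ge4$.

Property (T) leaves two gaps. It fails for $n=2,3$ [Mc, GL]. And in no rank does it exclude finite components of $\overline N_n(G)$.

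### New results

**Theorem A.** *Let $n\ge\max\{3,\operatorname{rank}G\}$. Then $h(N_n(G))>0$ in each of the following cases.*

1. *$G$ is virtually indicable. This includes all infinite elementary amenable groups.*
2. *$G$ has an infinite quotient that is linear over some field.*
3. *A finite-index subgroup of $G$ has a nontrivial left-orderable quotient.*
4. *A finite-index subgroup of $G$ acts isometrically on an $\mathbb R$-tree without a global fixed point.*

The new case is $n=3$. The bound is optimal in all four cases, as $D_\infty$ shows. In particular, this is the sharp form of [MN, Theorem 1.2].

**Theorem B.** *If $G$ has a nontrivial left-orderable quotient and $n\ge\max\{2,\operatorname{rank}G\}$, then*
$$h(N_n(G))\ge\frac{4n(n-1)}{n+2}.$$
*Moreover $h(N_2(\mathbb Z))=2$ and $h(N_n(\mathbb Z))\le4(n-1)$. So the bound is attained for $n=2$ and is asymptotically sharp.*

**Theorem C.** *Suppose $G$ has an infinite quotient that is linear over $\mathbb C$. For $n\ge3$, every component of $\overline N_n(G)$ is infinite. For $n\ge4$, we have $h(\overline N_n(G))\ge c_n$, where $c_n>0$ depends only on $n$.*

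The main ingredient of Theorem C is the following.

**Theorem D.** *Let $n\ge3$, and let $\rho\colon F_n\to GL_d(\mathbb C)$ be a representation whose conjugacy class has a finite orbit under $\operatorname{Aut}F_n$. Then every composition factor of $\rho$ has finite image, so $\rho(F_n)$ is virtually unipotent. In particular, $\operatorname{Inn}F_n$ has virtually unipotent image in every finite-dimensional complex representation of $\operatorname{Aut}F_n$.*

Grunewald and Lubotzky conjectured that this last image is virtually solvable [GL, Lu]. Formanek and Procesi [FP] proved virtual solvability on proper free factors. Avni and Gelander [AG] recently proved virtual unipotence on proper free factors for $n\ge5$, leaving the conjecture open. Landesman and Litt [LL] treated representations whose dimension is small compared with $\sqrt n$.

Only the last assertion of Theorem C uses property (T). We do not decide whether $N_3(G)$ is nonamenable for *every* infinite $G$, for example the Grigorchuk group. Nor do we decide whether the last assertion of Theorem C holds for $n=3$.

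## 2. Cohomology of finite covers

Farb and Hensel [FH] used edge slides to show that, for $n\ge3$, nonzero *homology* classes of finite covers of a rose have infinite orbits. We need a statement about *cohomology*, which does not follow formally from theirs without semisimplicity of the representation. We combine their slides with a positivity argument and the following result.

**Pants theorem** (Boggi–Putman–Salter [BPS, Theorems D and D′, and the remark on punctured surfaces]). *Let $\widetilde\Sigma\to\Sigma$ be a finite cover of an oriented punctured surface with a pants decomposition. Then $H_1(\widetilde\Sigma;\mathbb Q)$ is spanned by loops that either cover a simple closed curve or project into one of the pairs of pants.*

**Proposition 2.1.** *Let $n\ge3$, let $R$ be a characteristic subgroup of finite index in $F$, and let $V=\operatorname{Hom}(R,\mathbb R)$. Then $\operatorname{Aut}F$ preserves no Borel probability measure on $\mathbb P(V)$.*

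*Proof.* Put $Q=F/R$. A *cocycle* is a map $\beta\colon Q\times F\to\mathbb R$ with
$$\beta(q,gg')=\beta(q,g)+\beta(qg,g').$$
Cocycles are the same as 1-cochains on the Cayley graph of $Q$, whose fundamental group is $R$. Hence $\beta\mapsto\beta(1,\cdot)|_R$ maps the cocycles onto $V$. Its kernel consists of the cocycles $y(qg)-y(q)$, where $y\colon Q\to\mathbb R$.

Given a decomposition $F=A*\langle c\rangle$ and an element $w\in A\cap R$, the associated *slide* $\alpha$ fixes $A$ pointwise and sends $c$ to $wc$. It acts trivially on $Q$. If $\beta$ represents $\varphi\in V$, then $\varphi\circ\alpha-\varphi$ is represented by the cocycle that vanishes on $Q\times A$ and takes the value $\beta(q,w)$ at $(q,c)$.

This has two consequences. First, $(\alpha-1)^2=0$ on $V$. Second, if $\varphi\circ\alpha=\varphi$, there is $y\colon Q\to\mathbb R$ with
$$y(qa)=y(q)\quad(a\in A),\qquad y(qc)-y(q)=\beta(q,w).\tag{1}$$

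*Claim: if $\varphi$ is fixed by all slides, then $\varphi=0$.*

Fix a decomposition $F=A*\langle c\rangle$. For an orbit $C$ of $A$ acting on $Q$ by right multiplication, put
$$\theta_C(a)=\sum_{q\in C}\beta(q,a).$$
This is a homomorphism $A\to\mathbb R$.

Let $a$ belong to a basis of $A$. Since $n\ge3$, this basis has another member $b$. Let $k=|Q|$ and apply (1) to the slide $b\mapsto a^kb$. It gives $\beta(q,a^k)=y'(qb)-y'(q)$ for some $y'$. Summing over $C$ yields $k\theta_C(a)=0$. Thus $\theta_C=0$.

Now let $w\in A\cap R$ and take $y$ as in (1). Since $y$ is constant on each orbit $C$,
$$\frac12\sum_q\bigl(y(qc)-y(q)\bigr)^2=-\sum_qy(q)\bigl(y(qc)-y(q)\bigr)=-\sum_Cy(C)\,\theta_C(w)=0.$$
So $\varphi(w)=\beta(1,w)=0$. Hence $\varphi$ vanishes on every element of $R$ that lies in a proper free factor of $F$.

Identify $F=\langle g_1,\dots,g_n\rangle$ with the fundamental group of a sphere with $n+1$ punctures. Every homotopically nontrivial simple closed curve represents a primitive element. The pants of the standard decomposition have fundamental groups $\langle g_1\cdots g_{j-1},g_j\rangle$ for $2\le j\le n$. These are free factors of rank $2<n$, and so are their conjugates. By the pants theorem, $H_1(R;\mathbb Q)$ is spanned by elements of $R$ lying in proper free factors. This proves the claim.

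Finally, suppose that a slide $\alpha$ moves $\varphi$, and put $\delta=\varphi\circ\alpha-\varphi$. Then $\delta$ is fixed by $\alpha$, and
$$[\varphi\circ\alpha^k]=[\varphi+k\delta]\longrightarrow[\delta]\ne[\varphi].$$
So $[\varphi]$ is not recurrent for $\alpha$. There are countably many slides, and by the claim no point of $\mathbb P(V)$ is recurrent for all of them. Poincaré recurrence now excludes an invariant probability measure. ∎

## 3. Proof of Theorem A

Let $X=\operatorname{Epi}(F,G)$ and suppose that $h(N_n(G))=0$. By Følner's criterion, this is equivalent to the existence of an $\operatorname{Aut}F$-invariant mean $m$ on $X$. An equivariant map $\pi$ from $X$ to a compact metrizable $\operatorname{Aut}F$-space sends $m$ to an invariant Borel probability measure $\nu$. It satisfies $\nu(O)\le m(\pi^{-1}O)$ for open sets $O$.

In cases 1, 3 and 4, let $G_0$ be the finite-index subgroup given by the hypothesis. Let $R$ be the intersection of all subgroups of $F$ of index at most $[G:G_0]$. Then $R$ is characteristic and of finite index. For every $x\in X$, the group $x(R)$ is a finite-index subgroup of $G_0$.

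**Case 1.** Let $\psi\colon G_0\to\mathbb Z$ be onto. The map $x\mapsto[\psi\circ x|_R]$ is well defined and equivariant. This contradicts Proposition 2.1.

**Case 2.** Let $L$ be the linear quotient. If $L$ is virtually solvable, it is virtually indicable, and case 1 applies. Otherwise $h(N_n(L))>0$ by [Ma, BG]. But $m$ pushes forward to an invariant mean on $\operatorname{Epi}(F,L)$, a contradiction.

**Case 3.** We use the recurrence argument of Witte Morris [Mo]. Let $\mathcal S$ be the set of nonzero functions $s\colon R\to\{0,\pm1\}$ that are the sign function of a left order on a quotient of $R$. It is compact in the product topology, because $R$ is finitely generated. Pulling back the given order defines an equivariant map $X\to\mathcal S$, and hence an invariant measure $\nu$.

Apply Poincaré recurrence to the inner automorphisms. For almost every $s$, whenever $s(a)=s(b)=1$ there is $k\ge1$ with $s(b^{-k}ab^k)=1$. Then $ab^k>b^k\ge b$, so the order is Conradian.

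By Conrad's theorem [Con], a nontrivial finitely generated group with a Conradian order has a nonzero nondecreasing homomorphism to $\mathbb R$. So for almost every $s$ there is a unit vector $\varphi\in V$, for some fixed norm, such that $s(g)\ge0$ implies $\varphi(g)\ge0$.

This $\varphi$ is unique. Indeed, for distinct unit vectors $\varphi,\varphi'$ there is $g$ with $\varphi(g)>0>\varphi'(g)$, and no value of $s(g)$ is compatible with both. The set of pairs $(s,\varphi)$ is compact. Hence $s\mapsto[\varphi]$ is continuous and equivariant on a closed set of full measure. This contradicts Proposition 2.1.

**Case 4.** We use the following facts about actions of a finitely generated group on $\mathbb R$-trees and their translation length functions $\ell$ [CM].

- An action without a global fixed point has $\ell\ne0$. The projective classes of nonzero length functions form a compact metrizable space.
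- If $\ell(a),\ell(b)>0$ and $\ell(ab)>\ell(a)+\ell(b)$, then $a,b$ freely generate a free group.
- If $\ell\ne0$ and there is no such pair, the action preserves an end or a line. Then $\ell$ is the absolute value of a homomorphism on a subgroup of index at most 2.

The group $x(R)$ has no fixed point, since otherwise $G_0$ would have a finite orbit and hence a fixed point. Pulling back by $x$ therefore gives an invariant measure $\nu$ on the projective length functions of $R$.

Fix $a,b\in R$. Let $Y$ be the set of $x\in X$ such that $x(a),x(b)$ freely generate a free group of rank 2. If $Y$ is nonempty, the nonabelian free group $\langle\iota_a,\iota_b\rangle$ preserves $Y$. It acts freely there, because $x\circ\iota_g=x$ forces $x(g)$ to be central. Hence $m(Y)=0$. So the open set defined by the inequalities in the second fact is $\nu$-null.

Let $R_1$ be the subgroup generated by the squares in $R$. By the third fact, almost every $\ell$ satisfies $\ell|_{R_1}=|\varphi|$ for some nonzero $\varphi\in\operatorname{Hom}(R_1,\mathbb R)$. This $\varphi$ is unique up to sign, and $[\ell]\mapsto[\varphi]$ is continuous and equivariant. This contradicts Proposition 2.1 for $R_1$. ∎

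## 4. Proof of Theorem B

Let $s\colon G\to\{0,\pm1\}$ be the sign function of the ordered quotient. Put $\eta=n/(n+2)$, so that $\eta\ge\frac12$. If the move $\mu$ multiplies $x_i$ on either side by $x_j^\varepsilon$, where $\varepsilon=\pm1$, define its weight by
$$\omega(x,\mu)=\begin{cases}1&\text{if }s(x_i)=s(x_j^\varepsilon)\ne0,\\ \eta&\text{if }s(x_i)=0\ne s(x_j),\\ 0&\text{otherwise.}\end{cases}$$
Inversions have weight 0.

The flow $\Theta(x,\mu)=\omega(x,\mu)-\omega(\mu x,\mu^{-1})$ is antisymmetric and at most 1. Therefore
$$|\partial S|\ge\sum_{x\in S}\sum_\mu\Theta(x,\mu).$$

Consider the eight multiplication moves that involve a given pair of coordinates. Let $a,b$ be the images of these coordinates in the ordered quotient. Inverting a coordinate permutes the moves and preserves the weights, so we may assume $a,b\ge1$.

- If $a=b=1$, the pair contributes 0 to $\sum_\mu\Theta(x,\mu)$.
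- If exactly one of $a,b$ is trivial, it contributes $4\eta$.
- Suppose $a,b>1$. The four moves with $\varepsilon=1$ contribute 4. The other four have weight 0 and produce the entries $ab^{-1}$, $ba^{-1}$, $b^{-1}a$, $a^{-1}b$. Their reverses have weight $1$, $\eta$ or $0$ according as the new entry is positive, trivial or negative. These entries form two inverse pairs. So the total is 2 if $a\ne b$, and $4-4\eta\le2$ if $a=b$.

If exactly $k$ coordinates have nontrivial image, then $1\le k\le n$ and
$$\sum_\mu\Theta(x,\mu)\ge4\eta k(n-k)+2(1-\eta)k(k-1).$$
The right side is concave in $k$. It equals $4n(n-1)/(n+2)$ at both $k=1$ and $k=n$, which proves the lower bound.

For $G=\mathbb Z$, the set $\{(\pm1,0,\dots,0)\}$ has boundary ratio $4(n-1)$. For $n=2$, the set $\{0,\pm1\}^2\setminus\{(0,0)\}$ has boundary ratio $16/8=2$. ∎

## 5. Proof of Theorem D

Composition factors of $\rho$ also have finite orbits, so we assume that $\rho$ is irreducible. Let $\mathcal O$ be its finite orbit of isomorphism classes, and put
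$$\hat\rho=\bigoplus_{\rho'\in\mathcal O}\rho',\qquad \mathcal A=\hat\rho(\mathbb C[F])=\prod_{\rho'\in\mathcal O}M_d(\mathbb C).$$
The kernel of $\mathbb C[F]\to\mathcal A$ is invariant under $\operatorname{Aut}F$. We obtain a representation
$$\sigma\colon\operatorname{Aut}F\to GL(\mathcal A),\qquad\sigma(\alpha)\hat\rho(g)=\hat\rho(\alpha g).$$
Here $\sigma(\iota_g)$ is conjugation by $\hat\rho(g)$.

If a character $\chi$ of a free group of rank at least 2 has a finite orbit under automorphisms, then it has finite order. Indeed, $\chi(a^kb)$ takes finitely many values for distinct basis elements $a,b$. In particular, each $\det\rho'$ has finite order.

We first treat free factors, then show that $\rho$ is unitary, and then that its image is finite.

### 5.1. Free factors

**Lemma 5.1.** *For every proper free factor $A$, all composition factors of $\hat\rho|_A$ have finite image.*

*Proof.* We may assume $F=A*\langle c\rangle$, so that $A$ has rank at least 2. For $w\in A$, let $\tau_w$ fix $A$ pointwise and send $c$ to $cw$. Then $w\mapsto\tau_w$ is a homomorphism, $\tau_w$ commutes with $\iota_u$ for $u\in A$, and
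$$\iota_c^{-1}\tau_w\iota_c=\iota_w\tau_w.\tag{2}$$
These are the relations used by Formanek and Procesi [FP].

Let $A\times A$ act on $\mathcal A$ by $(u,w)\mapsto\sigma(\iota_u\tau_w)$. Its composition factors have the form $U_i\otimes W_i$, with $U_i$ and $W_i$ irreducible. Up to multiplicity, the $U_i$ are the composition factors of $u\mapsto\sigma(\iota_u)$. Every automorphism of $A$ extends to $F$, and so permutes their isomorphism classes. Hence each $\det U_i$ has finite order.

Fix $w\in A$ and an arbitrary group homomorphism $v\colon\mathbb C^*\to\mathbb R$. Let $a_{ij}$ and $b_{ik}$ be the values of $v$ on the eigenvalues of $U_i(w)$ and $W_i(w)$, listed with multiplicity. By (2), $\sigma(\iota_w\tau_w)$ and $\sigma(\tau_w)$ have the same eigenvalues. Therefore
$$\sum_{i,j,k}(a_{ij}+b_{ik})^2=\sum_{i,j,k}b_{ik}^2.$$
The cross terms vanish, because $\sum_ja_{ij}=v(\det U_i(w))=0$. So every $a_{ij}$ is 0. As $v$ was arbitrary, all eigenvalues of $\sigma(\iota_w)$ are roots of unity.

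These eigenvalues include all ratios of eigenvalues of $\rho'(w)$. Since $\det\rho'$ has finite order, the eigenvalues of $\hat\rho(w)$ are also roots of unity. They have bounded degree over a fixed finitely generated field, so only finitely many occur as $w$ varies. Thus each composition factor of $\hat\rho|_A$ has only finitely many traces. By Burnside's theorem, its image is finite. ∎

### 5.2. Energy of flat bundles

A Hermitian metric $H$ on a flat bundle $\mathcal V$ over a Riemann surface $Y$ is an equivariant map from $\widetilde Y$ to the nonpositively curved space $GL_d(\mathbb C)/U(d)$. Put
$$\mathcal E(Y,\mathcal V)=\inf_H\int_Y|dH|^2,$$
the infimum being over locally Lipschitz metrics. We omit $\mathcal V$ when it is understood. A $K$-quasiconformal diffeomorphism changes $\mathcal E$ by a factor of at most $K$.

We use two results for a closed surface of genus at least 2 and an irreducible flat bundle.

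- The infimum is attained by a harmonic metric [Cor].
- For fixed monodromy, $\mathcal E$ is plurisubharmonic on Teichmüller space. This is Toledo's theorem [Tol]; see [Toš] for this formulation.

A *punctured surface* is a compact Riemann surface minus finitely many points. We identify a neighbourhood of each puncture with a half-cylinder $[0,\infty)\times S^1$, with height $y=-\log|z|$ for a local coordinate $z$. Norms of forms are taken in a conformal metric that is cylindrical on these ends.

**Lemma 5.2.** *Let $\mathcal V$ be a flat bundle on a punctured surface $Y$. If its composition factors are unitary, then $\mathcal E(Y,\mathcal V)=0$. If we only assume that the monodromy at each puncture has eigenvalues of modulus 1, then $\mathcal E(Y,\mathcal V)<\infty$.*

*Proof.* Take a flat filtration $\mathcal V_1\subset\mathcal V_2\subset\cdots$ with flat metrics $H_j$ on the successive quotients. Split it smoothly, with the splitting parallel along the rays of each half-cylinder. The connection is then a direct sum of unitary connections plus a bounded, strictly upper triangular 1-form.

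For $T\geq 1$, let $\lambda=T+y$ on the half-cylinders and $\lambda=T$ elsewhere. The metric $H=\bigoplus_j\lambda^{2j}H_j$ satisfies
$$|dH|\le C\bigl(\lambda^{-1}+|d\log\lambda|\bigr)\le2C\lambda^{-1},$$
with $C$ independent of $T$. Its energy is $O(1/T)$, which proves the first assertion.

For the second, make this construction separately on each half-cylinder and extend the metric over the compact remainder. ∎

Now let $Y$ be a possibly disconnected punctured surface with a flat bundle. Suppose some of its punctures are paired. For each pair, fix an orientation-reversing isometry between the circles at height 0, covered by an isomorphism of flat bundles. Transport these identifications along the rays. Cutting the paired half-cylinders at height $L$ and gluing gives a Riemann surface $Y_L$ with a flat bundle.

**Lemma 5.3.** $\limsup_{L\to\infty}\mathcal E(Y_L)\le\mathcal E(Y)$.

*Proof.* Take a metric of finite energy on $Y$. The gluing data let us regard its restrictions to two paired half-cylinders as metrics $H_1,H_2$ on a single flat bundle over $[0,\infty)\times S^1$. Their pointwise distance $\delta$ has finite Dirichlet integral. By Cauchy–Schwarz, $\int_{S^1}\delta(y,\cdot)^2=o(y)$.

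On $[L/2,L]\times S^1$, replace $H_1$ by the geodesic interpolation $H$ from $H_1$ to $H_2$ with parameter $2y/L-1$. Nonpositive curvature gives
$$|dH|\le|dH_1|+|dH_2|+2\delta/L.$$
So the energy of $H$ on this cylinder tends to 0 as $L\to\infty$. The metrics now agree at height $L$, and they glue to a metric on $Y_L$. ∎

### 5.3. The representation is unitary

Fix a set $P\subset\mathbb P^1$ of $n$ points, and put
$$B=\mathbb P^1\setminus P,\qquad X_t=B\setminus\{t\}\quad(t\in B).$$
Then $\pi_1X_t\cong F$. The orbit $\mathcal O$ defines a finite set $\mathcal O_t$ of flat bundles on $X_t$, which does not depend on the chosen isomorphism. Define
$$e(t)=\sum_{\mathcal V\in\mathcal O_t}\mathcal E(X_t,\mathcal V).$$
Peripheral loops are primitive, so $e(t)<\infty$ by Lemmas 5.1 and 5.2. Quasiconformal comparison shows that $e$ is continuous.

**Step 1: $e(t)\to0$ as $t$ approaches a point of $P$.** Choose the coordinate $z$ so that this point is 0. Then $X_t$ is obtained from
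$$Y_1=B,\qquad Y_2=\mathbb P^1\setminus\{0,1,\infty\}$$
by the gluing $zw=t$, where $w$ is the coordinate on $Y_2$.

In suitable peripheral generators $g_0,\dots,g_n$ with product 1, the two sides have fundamental groups $\langle g_2,\dots,g_n\rangle$ and $\langle g_0,g_1\rangle$. Any $n$ of the $g_i$ form a basis. Since $n\ge3$, both groups are proper free factors. By Lemmas 5.1 and 5.2, each bundle in $\mathcal O_t$ has $\mathcal E=0$ on both sides.

Lemma 5.3 gives $e(t)\to0$ along the positive real axis. Changing $\arg t$ by at most $2\pi$ is a uniformly quasiconformal twist of the neck. Hence $e(t)\to0$ as $t\to0$.

**Step 2: $e$ is subharmonic.** Fix $t_0\in B$ and $\mathcal V\in\mathcal O_{t_0}$. Continue $\mathcal V$, with constant monodromy, to bundles $\mathcal V_t$ for $t$ in a small disc $D$ around $t_0$. Let $Z$ be the mirror image of $X_{t_0}$, carrying the bundle $\mathcal V$.

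Glue $X_t$ to $Z$ at all $n+1$ pairs of corresponding punctures, at height $L$. Use fixed local coordinates at $P$, a fixed multiple of $z-t$ at $t$, and on $Z$ the conjugates of the coordinates of $X_{t_0}$. This gives closed surfaces $S_{t,L}$ of genus $n$ that vary holomorphically with $t$.

The surface $S_{t_0,L}$ is a double. Pull $\mathcal V$ back by the folding map and continue it over $D$. The resulting monodromy is irreducible. By Toledo's theorem, $t\mapsto\mathcal E(S_{t,L})$ is subharmonic. We claim that
$$\lim_{L\to\infty}\mathcal E(S_{t,L})=\mathcal E(X_t,\mathcal V_t)+\mathcal E(Z,\mathcal V).\tag{3}$$

Lemma 5.3 gives the upper bound. For the lower bound, take harmonic metrics $H_L$ on $S_{t,L}$. Their energies are bounded. By the interior gradient estimate for harmonic maps into nonpositive curvature, they are uniformly Lipschitz on compact subsets of $X_t$ and of $Z$.

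On each of these two surfaces, rescale $H_L$ by a constant so that its value at a base point has determinant 1. The generators of the monodromy group move these values a bounded distance in $SL_d(\mathbb C)/SU(d)$. The values therefore stay in a compact set. Otherwise the monodromy would fix a point at infinity, and hence a proper flag, contrary to irreducibility.

By Arzelà–Ascoli and lower semicontinuity, a subsequence converges to a metric on $X_t\sqcup Z$ of energy at most $\liminf\mathcal E(S_{t,L})$. This proves (3). It also shows that the infimum $\mathcal E(X_t,\mathcal V_t)$ is attained.

The surfaces $S_{t,L}$ and $S_{t_0,L}$ are quasiconformally equivalent, uniformly in $t\in D$ and large $L$. To see this, use a diffeomorphism that is a translation near $t_0$ and the identity near $P$. So the convergence in (3) is bounded, and the sub-mean inequality passes to the limit. The last term of (3) does not depend on $t$. Summing over $\mathcal V$ proves Step 2.

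By the maximum principle, $e\equiv0$. Since the infima are attained, every bundle in $\mathcal O_t$ has a flat metric. Thus $\hat\rho$ is unitary, and its restrictions are completely reducible. Lemma 5.1 now gives
$$\hat\rho(A)\text{ is finite for every proper free factor }A.\tag{4}$$
Moreover $\sigma$ is unitary for the form $\operatorname{tr}(ab^*)$ on $\mathcal A$, because the character of $\hat\rho$ is invariant under $\operatorname{Aut}F$.

### 5.4. The image is finite

We use the existence of the Shafarevich morphism [Ey, CCE, DY] in the following form.

*Let $M$ be a smooth complex projective variety with a semisimple complex representation of $\pi_1M$. There is a holomorphic map $\mathrm{sh}$ from $M$ to a complex space that contracts an irreducible curve if and only if the representation has finite image on the fundamental group of the normalization of that curve.*

The idea of applying this theory to singular fibres whose components have finite monodromy goes back to [LR, BK].

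Let $U=\{(t,z):t\in B,\ z\in X_t\}$. This is a fibre bundle over the aspherical surface $B$, so $F=\pi_1X_t$ is a normal subgroup of $\pi_1U$. Composing the conjugation map $\pi_1U\to\operatorname{Aut}F$ with $\sigma$ gives a unitary representation of $\pi_1U$, which we also call $\sigma$.

Let $\overline U$ be the blow-up of $\mathbb P^1\times\mathbb P^1$ at the points $(p,p)$, $p\in P$. Then $\overline U\setminus U$ has normal crossings. The fibre over $p$ is $\overline Y_1\cup\overline Y_2$, in the notation of Step 1.

For a small regular neighbourhood $T_i$ of $\overline Y_i$, the set $T_i\cap U$ is homotopy equivalent to $Y_i\times S^1$. This can be read off from the coordinates $(t,z)$ for $i=1$ and $(t,w)$ for $i=2$.

The circle factor acts on $F$ as the Dehn twist about the neck curve $\gamma$. It fixes $\pi_1Y_i$ pointwise and conjugates the group of the other side by $\gamma^{\pm1}$. By (4), $\hat\rho(\gamma)$ has finite order, so a power of this twist acts trivially on $\mathcal A$. Also $\sigma(\pi_1Y_i)$ is finite by (4). Hence
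$$\sigma\bigl(\pi_1(T_i\cap U)\bigr)\text{ is finite}.\tag{5}$$
At a boundary point outside these fibres, the local fundamental group is generated by a peripheral loop of $X_t$. Its image is again finite by (4).

By Selberg's lemma, there is a finite connected cover $U'\to U$ such that $\sigma(\pi_1U')$ is torsion-free. Choose a smooth projective compactification $M$ of $U'$ for which the covering map extends to a morphism $M\to\overline U$. Meridians of the boundary divisors of $M$ have monodromy of finite order, hence trivial monodromy. So $\sigma$ descends to a unitary representation of $\pi_1M$. Let $\mathrm{sh}$ be its Shafarevich morphism, and let $f\colon M\to\mathbb P^1$ be given by the coordinate $t$.

Fix $p\in P$. Each irreducible component of $f^{-1}(p)$ lies in the preimage of some $T_i$. Loops in this open set can be pushed into $U'$, so by (5) their monodromy is trivial. Hence $\mathrm{sh}$ contracts every component, and $\mathrm{sh}(f^{-1}(p))$ is a finite set.

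Let $\Omega$ be a Stein neighbourhood of this finite set. Since $f$ is proper, $\mathrm{sh}(f^{-1}(t))\subset\Omega$ for $t\in B$ close to $p$. A holomorphic map from a compact irreducible curve to a Stein space is constant. So $\mathrm{sh}$ also contracts every component of $f^{-1}(t)$.

One of these components compactifies a finite cover of $X_t$. Thus $\sigma$ has finite image on a finite-index subgroup of $\operatorname{Inn}F$, and hence on $\operatorname{Inn}F$. This says that $\rho(F)$ has finite image in $PGL_d(\mathbb C)$. Since $\det\rho$ has finite order, $\rho(F)$ is finite.

This proves the first assertion of Theorem D. For the last, note that the restriction to $\operatorname{Inn}F$ of a representation of $\operatorname{Aut}F$ has an $\operatorname{Aut}F$-invariant conjugacy class. ∎

## 6. Proof of Theorem C

Suppose that $\overline N_n(G)$ has a finite component, with $n\ge3$. The same then holds for every quotient of $G$, so we may assume that $G$ is an infinite subgroup of $GL_d(\mathbb C)$. Let $x\colon F\to G$ represent a vertex of this component.

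The conjugacy class of $x$ has a finite orbit. By Theorem D, $G$ is virtually nilpotent, and hence virtually indicable. Choose $\psi$ and $R$ as in case 1 of Section 3, and put $\varphi=\psi\circ x|_R\ne0$.

The orbit of $x$ is a finite union of $\operatorname{Inn}F$-orbits, and $\operatorname{Inn}F$ acts on $\operatorname{Hom}(R,\mathbb R)$ through the finite group $F/R$. So $[\varphi]$ has a finite orbit under $\operatorname{Aut}F$. The uniform measure on this orbit contradicts Proposition 2.1.

Thus every component is infinite, and $\ell^2(\overline N_n(G))$ has no nonzero invariant vector. For $n\ge4$, property (T) [KNO, KKN, Ni], applied to the indicator functions of finite sets, gives $h(\overline N_n(G))\ge c_n>0$. ∎
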